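# The Mumford–Shah conjecture for the $p$-Dirichlet energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study planar local minimizers of $\int|\nabla u|^p+\mathcal H^1(S_u)$ for every $1<p<\infty$. This free discontinuity problem is the dual counterpart of the optimal compliance problem, with a nonlinear equation and no connectedness assumption.

We prove that the discontinuity set is locally a finite union of arcs. They are $C^{1,\alpha}$ up to their ends and meet only by three at 120 degrees. Every blow-up limit is a line, a propeller or an explicit cracktip. The proof rests on a pointwise identity for the second variation, a dimension count for cracks with finitely many components, and a nonlinear length–area inequality.

## 1. Introduction and main results

Fix an open set $\Omega\subset\mathbb R^2$ and $1<p<\infty$. For $u\in SBV_{loc}(\Omega)$ with jump set $S_u$, put
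$$\mathcal F(u;U):=\int_U|\nabla u|^p\,dx+\mathcal H^1(S_u\cap U).$$
One may think of $u$ as the antiplane displacement of a brittle power-law material. By a *minimizer* we mean a locally bounded $u$ such that $\mathcal F(u;U)$ is finite and $\mathcal F(u;U)\le \mathcal F(u';U)$ whenever $\{u\ne u'\}\Subset U\Subset\Omega$.

**Problem 1.1.** Describe the crack $K:=\overline{S_u}\cap\Omega$ of a minimizer.

For $p=2$, Mumford and Shah [MS] conjectured that $K$ is locally a finite union of $C^1$ arcs. Partial regularity is treated in [AFP, Da], regularity at endpoints in [AnM, DFG], and blow-up limits under topological assumptions in [Bo, BD, DL]. The conjecture was proved in 2026 by Deangelis [De]; see also [OA]. The arguments of [Bo, DL, De] depend on the linearity of the equation.

Chambolle, Lamboley, Lemenant and Stepanov [CLLS] found that the optimal compliance problem is dual to the Mumford–Shah problem. They deduced that optimal connected sets are finite unions of curves when $p=2$. For $p\neq2$, Bulanyi and Lemenant [BL] proved regularity almost everywhere for the compliance problem, and identified the lack of a suitable monotonicity formula as the obstacle to classifying blow-ups. For linear elasticity, a classification was recently obtained for connected cracks [LLN]. For $\mathcal F$ with $p\ne2$, existence and density estimates are classical [CL, FMT], but we know of no earlier description of the singular points.

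### Main results

The *cracktip* is the function on $\mathbb C\setminus[0,\infty)$ given, for $R>0$ and $0<\psi<\pi$, by
$$z=Re^{i\psi}\big((p-1)\cos\psi+i\sin\psi\big),\qquad u=p\,\kappa^{1/p}R^{1-1/p}\cos\psi,\qquad \kappa:=\frac2{\pi p^2}.\tag{1.1}$$
It is a multiple of the homogeneous $p$-harmonic function of the slit plane (see [Ar]). For $p=2$ it equals $\sqrt{2r/\pi}\cos(\theta/2)$. We keep the name after rigid motions, changes of sign and addition of constants. A *propeller* is a union of three half-lines meeting at 120 degrees.

**Theorem 1.2.** *Let $1<p<\infty$. There are $\alpha,c>0$, depending only on $p$, such that the following holds.*

**Part I: blow-up limits.**

*(i) Every limit, with nonempty crack, of minimizers in discs exhausting the plane is a line or a propeller with $\nabla u=0$, or a cracktip.*

**Part II: regularity.** *Let $u$ be a minimizer in $\Omega$.*

*(ii) Near each of its points, $K$ is an arc through the point, an arc ending there, or three arcs meeting there at 120 degrees. The arcs are $C^{1,\alpha}$ up to their ends and $C^{2,\alpha}$ in their interior.*

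*(iii) Two distinct endpoints $x,y$ satisfy $|x-y|\ge c\operatorname{dist}(x,\partial\Omega)$.*

*(iv) Near an endpoint $x$, $|\nabla u(y)|$ is comparable to $|y-x|^{-1/p}$. Elsewhere it is locally bounded. In particular $\nabla u\in L^{2p,\infty}_{loc}(\Omega)$.*

Limits are defined in Section 4. Assertion (i) is Theorem 7.2. The others follow from it, Theorem 3.3 and Proposition 5.3. We do not treat fidelity terms or regularity at $\partial\Omega$.

### Basic techniques and background idea

As in [CLLS], we use the conjugate $v$ of $u$, which solves a Dirichlet problem. Now $v$ may take different values on different components of $K$, and the main task is to exclude compact components.

Deangelis [De] does this for $p=2$ by adding the second variations along two perpendicular translations of a piece of $K$. He then applies the Hodge decomposition of the whole plane, and concludes by unique continuation. We borrow the first and last of these ideas. With weights $1$ and $1/(p-1)$, the sum of the two variations turns out to be a square for every $p$ (Lemma 6.1).

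The Hodge argument does not carry over, because the linearized equation is degenerate and has coefficients that jump across $K$. Instead we translate all components independently. For $n$ components there are $2n$ parameters, while making the square small costs only $n+o(n)$ linear conditions. This bounds $n$.

The count needs $n<\infty$. We therefore apply it to minimizers among cracks with finitely many components, an approximation used in [DMS]. A uniqueness argument then transfers the result to every minimizer. When $v$ is constant on $K$, we replace Bonnet's monotonicity formula by a nonlinear version of Ahlfors' length–area method (Lemma 5.1).

## 2. Preliminaries

### 2.1. Notation

- $P:=p-1$ and $q:=p/P$. We identify $\mathbb R^2$ with $\mathbb C$, and $J$ is multiplication by $i$.
- A *pair* $(u,K)$ consists of a relatively closed $K$ of locally finite length and of $u\in L^\infty_{loc}(\Omega)\cap W^{1,p}_{loc}(\Omega\setminus K)$ with $\rho:=|\nabla u|\in L^p_{loc}(\Omega)$. We put $\tau:=\nabla u/\rho$.
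- $E(x,r):=\int_{B_r(x)}\rho^p$ and $\ell(x,r):=\mathcal H^1(K\cap B_r(x))$.
- The rescaled pair is $(r^{-1/q}u(x+r\,\cdot),(K-x)/r)$.

From now on $\Omega$ is a disc or the plane. We pass to subsequences without relabelling, and use three classical facts.

**(H1)** A nonconstant planar $p$-harmonic function has isolated critical points and is analytic elsewhere. At a critical point it is topologically $\operatorname{Re}z^k$ with $k\ge2$. Critical points are also isolated for $\operatorname{div}(\gamma|\nabla u|^{p-2}\nabla u)=0$ with $\gamma>0$ Lipschitz [Ma, AS].

**(H2)** A $p$-harmonic function that is constant on a $C^{1,\beta}$ boundary arc is $C^{1,\alpha}$ up to that arc, with estimates [Li].

**(H3)** A solution of a uniformly elliptic equation $\operatorname{div}(A\nabla w)=0$ in a planar domain, with $A$ symmetric, vanishes identically if it vanishes on an open set [AlM].

### 2.2. Minimal pairs

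By [CL, FMT], a minimizer defines a pair with $\mathcal H^1(K\setminus S_u)=0$, and $K$ is the support of its length measure.

**Definition 2.1.** A pair is a *constrained minimizer* if the following hold.

- $K=L\cap\Omega$, where $L$ is a compact set of finite length with finitely many components, and $K$ has no isolated point.
- The energy $\int\rho^p+\mathcal H^1(L)$ cannot be decreased by a modification in a compact subset of $\Omega$ that does not increase the number of components of $L$.

A *minimal pair* is a minimizer or a constrained minimizer.

None of the competitors in Sections 2–6 increases the number of components. Comparison with a circle gives
$$E(x,r)+\ell(x,r)\le2\pi r\quad\text{if }\overline B_r(x)\subset\Omega\text{ meets }K.\tag{2.1}$$
Let $\mathbf t$ be a unit tangent to $K$. Inner variations give $\operatorname{div}T=0$, where
$$T:=T_0+\mathbf t\otimes\mathbf t\,\mathcal H^1|_K,\qquad T_0:=\rho^p(I-p\,\tau\otimes\tau).$$
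Hence, for almost every disc $B$ with a given centre and all smooth $X$,
$$\int_B T:DX=\sum_i\mathbf t_i\cdot X(x_i)+\int_{\partial B}T_0\nu\cdot X.\tag{2.2}$$
Here $\{x_i\}=K\cap\partial B$, and the tangents $\mathbf t_i$ point outwards.

### 2.3. The conjugate function

Outer variations show that $\rho^{p-2}\nabla u$ is divergence free in $\Omega$. Define $v$ by $\nabla v=J\rho^{p-2}\nabla u$. Then $|\nabla v|^q=\rho^p$, and $v$ is $q$-harmonic off $K$. By (2.1), interior gradient estimates and Morrey's lemma, $v\in C^{0,1/p}_{loc}$, uniformly for pairs with locally bounded energy.

The next lemma uses a standard duality argument; compare [BV].

**Lemma 2.2.** *For a minimal pair, $v$ is constant on each continuum in $K$. It satisfies the maximum and minimum principles on every open $U\Subset\Omega$.*

*Proof.* Fix a disc $D\Subset\Omega$. Suppose that $\xi\in L^p(D)$, extended by zero, annihilates the smooth divergence free fields compactly supported off $K\cap\overline D$. Then $\xi=\nabla w$ off this set, with $w=0$ outside $\overline D$. Truncations of $w$ are outer variations, so $\int\rho^{p-2}\nabla u\cdot\xi=0$.

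By Hahn–Banach, $v$ is therefore a $W^{1,q}(D)$ limit of smooth functions $\phi_k$ that are locally constant near $K\cap \overline D$. A subsequence converges $\mathcal H^1$-a.e., which proves the first claim.

Let $\chi\in C_c^\infty(D)$ and let $g$ be $C^1$ and Lipschitz. We have $\int\nabla(\chi u)\cdot J\nabla g(\phi_k)=0$, and this passes to the limit. Given $a>\max_{\partial U}v$, take $g'=0$ on $(-\infty,a]$ and $g'>0$ on $(a,\infty)$. Take $\chi\in C_c^\infty(U)$ equal to $1$ near $U\cap\{v\ge a\}$. We get $\int_Ug'(v)\rho^p=0$, so $v\le a$ in $U$. The minimum principle is symmetric. ∎

## 3. Small energy implies regularity

We argue by compactness, in the tradition of [DCL, AFP, BL].

**Lemma 3.1.** *Let $(u_j,K_j)$ be minimal pairs in $B_1$ with $E_j(0,1)\to0$. Along a subsequence, $\mathcal H^1|_{K_j}\rightharpoonup\mathcal H^1|_\Sigma$, where $\Sigma$ is locally a line or a propeller.*

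*Suppose that $\Sigma$ is a cone in $B_R(x)$. Then, along a further subsequence, for a.e. $r<R$ and large $j$, the set $K_j\cap\partial B_r(x)$ consists of one point near each ray. The tangents $\mathbf t_i$ converge to the directions of the rays.*

*Proof.* We may assume $\sum_j E_j(0,1)<\infty$, so that $\int_{\partial B_r(x)}\rho_j^p\to0$ for a.e. $r$. The $K_j$ converge to a stationary varifold $V$.

If such a circle misses $K_j$ for infinitely many $j$, then (2.2) with $X(y)=y-x$ gives $\|V\|(B_r(x))=0$. By coarea, $\|V\|(\overline B_r(x))\ge r$ for $x\in\operatorname{spt}V$. So $V$ is rectifiable [Al], and its tangent cones are finite sums of rays with multiplicities $\theta_i$. By a diagonal argument, each tangent cone is itself a limit of minimal pairs with vanishing bulk energy.

Suppose then that $V$ is such a cone, with vertex $0$. By varifold convergence and coarea, for a.e. $r$ the points of $K_j\cap\partial B_r$ approach the rays, and $\sum(1-\mathbf t_i\cdot\nu)\to0$. Apply (2.2) with $X=\chi(y/|y|)\,y$, where $\chi$ selects one ray. It shows that exactly $\theta_i$ points approach the $i$-th ray. In particular $\theta_i$ is an integer.

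Replace $K_j\cap B_r$ by a shortest tree $\Gamma$ joining the ends of the rays, together with short arcs of $\partial B_r$ containing the crossing points. Extend $u_j$ from each remaining arc to the adjacent component of $B_r\setminus\Gamma$. The cost is at most $C\int_{\partial B_r}\rho_j^p$. We obtain $r\sum\theta_i\le\mathcal H^1(\Gamma)$.

Thus the cone is a line or a propeller, of multiplicity one. Finally, an integral stationary one-dimensional varifold is a locally finite union of segments [AA]. ∎

**Lemma 3.2.** *Let $(u_j,K_j)$ be minimal pairs in $B_1$ with $E_j:=E_j(0,1)>0$. Assume that $E_j\to0$ or that $\mathcal H^1(K_j)\to0$. Then every weak limit $\mu$ of $\rho_j^p/E_j$ satisfies $\mu(B_r)=O(r^2)$ as $r\to0$. In the second case the constant depends only on $p$.*

*Proof.* In the second case put $\Sigma=\emptyset$. We use the Poincaré inequality and compactness in $SBV$ [AFP, Theorem 4.14 and Proposition 7.5]. In each component of $B_1\setminus\Sigma$, after subtracting constants, $u_j/E_j^{1/p}$ converges in measure to a Sobolev function $U$. The gradients converge weakly, so $\mu\ge|\nabla U|^p$.

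Let $B=B_r(x)$ be a disc in which $\Sigma$ is a cone with $k\in\{0,2,3\}$ rays. For a.e. $r$ and along a subsequence, $K_j\cap\partial B$ has $k$ points, and the normalized traces are bounded in $W^{1,p}$ on the complementary arcs. They therefore converge strongly in $W^{1-1/p,p}$.

Let $\Gamma_j$ be the shortest tree on these points. Put $L_j=\mathcal H^1(\Gamma_j)$ and $\ell_j=\mathcal H^1(K_j\cap B)$. The tree is the image of $\Sigma\cap \overline B$ under a bi-Lipschitz map of $\overline B$ whose constants tend to $1$. Comparison gives
$$\mu(B)\le\int_B|\nabla U'|^p+\liminf_j\frac{L_j-\ell_j}{E_j}\tag{3.1}$$
for every $U'\in W^{1,p}(B\setminus\Sigma)$ with the trace of $U$ on $\partial B$. We claim that (3.1) holds without its last term. This is clear for $k=0$.

*Case $k=2$.* If $K_j\cap\overline B$ connects the two points, then $\ell_j\ge L_j$. Otherwise, $\Gamma_j$ with its middle third removed is an admissible competitor.

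On the two half-discs, $u_j$ is asymptotic to constants $c_j^\pm$. If $c_j^+-c_j^-\to0$, this competitor can be given bulk energy $o(1)$, contradicting $\ell_j\to2r$. So $|c_j^+-c_j^-|\ge c>0$.

For a.e. small $h$, along a subsequence, $u_j-c_j^\pm\to0$ uniformly on the two chords parallel to $\Sigma$ at distance $h$. Consider a perpendicular to $\Gamma_j$ that meets $\Gamma_j$ but not $K_j\cap\overline B$. It contains a segment of length at most $3h$ on which $u_j$ varies by at least $c/2$. Integrating over these lines gives $L_j-\ell_j\le Ch^PE_j$. Now let $h\to0$.

*Case $k=3$.* By the previous cases, $\mu=|\nabla U|^p+\mu_0\delta_x$ in $B$, and the normalized gradients converge strongly away from $x$. Also, $U$ is $p$-harmonic with a Neumann condition on the open rays.

Let $z_j$ be the vertex of $\Gamma_j$, and let $\beta_i\to0$ be the angle from $x_i-z_j$ to $\mathbf t_i$. Using translations in (2.2) shows that the $\beta_i$ agree up to $O(E_j+\max\beta_i^2)$. Using the rotation about $z_j$ gives $\sum|x_i-z_j|\sin\beta_i=O(E_j)$. Thus $\beta_i=O(E_j)$ and
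$$\sum_i\mathbf t_i\cdot(x_i-z_j)=L_j+O(E_j^2).$$
Now (2.2) with $X=y-z_j$, and the Pohozaev identity for $U$ in the three sectors, give
$$\frac{L_j-\ell_j}{E_j}\to(2-p)\mu(B)-(2-p)\int_B|\nabla U|^p=(2-p)\mu_0.$$
Taking $U'=U$ in (3.1) yields $P\mu_0\le0$. The claim follows.

Hence $\mu=|\nabla U|^p$ near $0$, and $U$ minimizes the energy with free values on $\Sigma$. If $0\notin\Sigma$, the interior gradient estimate concludes. Otherwise, the conjugate of $U$ in each sector can be taken to vanish on the straight sides. The sectors are convex, so a barrier in a half-disc bounds this conjugate by $C|y|$. Caccioppoli's inequality concludes. ∎

We call $K$ *regular* at $x$ if near $x$ it is empty, a $C^{1,1/4}$ arc through $x$ (a *flat point*), or three such arcs meeting at $x$ at 120 degrees (a *triple point*).

**Theorem 3.3.** *There are $\varepsilon_0,C>0$, depending only on $p$, with the following properties for minimal pairs in $B_R(x)$.*

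*(i) If $E(x,R)\le\varepsilon_0R$, then $E(y,r)\le C(r/R)^{3/2}E(x,R)$ for $y\in B_{R/2}(x)$ and $r\le R/2$.*

*(ii) If $x\in K$, then $\ell(x,R)\ge R/C$.*

*(iii) Suppose that $E_j(x,R)\le\varepsilon_0R$ and $K_j\to K$ locally in Hausdorff distance. Then $K$ is regular at $x$. In a fixed neighbourhood of $x$, the sets $K_j$ eventually have the same form as $K$, with arcs bounded in $C^{1,1/4}$.*

*Proof.* By Lemma 3.2 there is $\varepsilon>0$ such that $E(0,1)\le\varepsilon$ implies $E(0,r)\le r^{3/2}E(0,1)$ for some $r\in[\varepsilon,1/2]$. Iteration gives (i).

The radial field in (2.2) gives $(\ell/r)'\ge-C(E/r^2+E'/r)$. Therefore, when $E(y,r)\le\varepsilon_0r$,
$$\frac{\ell(y,s)}s\le\frac{\ell(y,r)}r+C\,\frac{E(y,r)}r\qquad(s<r).\tag{3.2}$$
The left side tends to $2$ as $s\to0$ at a dense set of points $y\in K$. If $\ell(x,R)/R$ is very small, Lemma 3.2 and (2.1) make $E(x,r)/r$ small for a fixed ratio $r/R$. Then (3.2) gives $\ell(x,r)\ge r/2$, a contradiction. This proves (ii).

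For (iii), let $x\in K$. By (i), (ii) and Lemma 3.1, we may rescale about $x$ so that the energies in $B_4$ are as small as we wish. We may also assume that $K_j$ is as close as we wish, as a set and as a measure, to a line or a propeller centred at $0$.

In the case of a line, (3.2) keeps $\ell_j(y,r)/r$ close to $2$ for all $y\in K_j\cap B_1$ and $r\le2$. By Lemma 3.1, $K_j$ is Reifenberg flat, hence a topological arc. At every scale, Lemma 3.1 and Chebyshev's inequality give a circle that meets $K_j$ twice and has $\int_{\partial B_r(y)}\rho_j^p\le Cr^{1/2}$.

Comparison with the chord shows that $\ell_j(y,r)$ exceeds the length of the chord by at most $Cr^{3/2}$. By Pythagoras, as in [CLLS, Section 5], the arc lies within $Cr^{5/4}$ of the chord. Summing over dyadic scales gives the $C^{1,1/4}$ bound.

In the case of a propeller, $\lim_{r\to0}\ell_j(y,r)/r$ exists at each $y\in K_j$ and equals $2$ or $3$. Points with value $2$ are flat by the first case. Exactly three arcs cross $\partial B_1$, so by parity some $y_j$ has value $3$. This point is necessarily near $0$.

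By (3.2), $\ell_j(y_j,r)/r$ stays close to $3$. So $K_j$ is close to a propeller centred at $y_j$ at all scales, and it consists of three arcs. Comparison with three radii gives $\ell_j(y_j,r)\le3r+Cr^{3/2}$, and we conclude as before. ∎

On a flat arc $v$ is constant. So (H2) applies, and $\operatorname{div}T=0$ gives
$$|\text{curvature of }K|=|\rho_+^p-\rho_-^p|.\tag{3.3}$$
Flat arcs are therefore $C^{2,\alpha}$. By Schauder theory, $v$ is $C^{2,\alpha}$ up to each side wherever $\rho>0$. These bounds are uniform along converging sequences.

Flatten the arc conformally, reflect, and apply (H1). This shows that the zeros of $\rho$ are isolated up to each side, unless $\rho\equiv0$ on that side. Finally, $\rho$ is bounded near a triple point, by the half-disc barrier and (H2).

## 4. Blow-up limits and first consequences

### 4.1. Compactness

We call $(v,K)$ a *limit pair* in $\Omega$ if there are minimal pairs, in discs exhausting $\Omega$ and with locally bounded energy, such that $v_j\to v$ locally uniformly and $K_j\to K$ locally in Hausdorff distance.

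The pair is *tame* if the approximants can be taken to be constrained minimizers. It is *global* if $\Omega=\mathbb R^2$ and $K\neq\emptyset$. The function $v$ determines $\nabla u$, $\rho$ and $E$. It is $q$-harmonic off $K$ and inherits the maximum principle. The *singular set* depends only on $v$:
$$\mathcal S:=\{x:\liminf_{r\to0}E(x,r)/r>0\}\subset K.$$

**Proposition 4.1.** *For a limit pair, $\mathcal S$ is closed and $\mathcal H^1(\mathcal S)=0$. The conclusion of Theorem 3.3(iii) holds at every $x\notin\mathcal S$. Moreover, $\nabla v_j\to\nabla v$ in $L^q_{loc}$ and $\mathcal H^1|_{K_j}\rightharpoonup\mathcal H^1|_K$.*

*Proof.* We first show that a minimal pair in $B_1$ with $h^2:=\int_{B_1}\rho$ small satisfies
$$E(0,1/2)\le Ch\,(1+E(0,1)).\tag{4.1}$$
By coarea, there is a grid $a+h\mathbb Z$ of regular values whose level curves in $B_1\setminus K$ have total length at most $h$. Add to $K$ those curves that meet $\overline B_{3/4}$. They stay in $B_{7/8}$. None is closed, since $\rho^{p-2}\nabla u$ is divergence free, so they end on $K$.

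Let $\hat u$ be $u$ rounded down to the grid. Let $\eta\in C^\infty_c(B_{3/4};[0,1])$ equal $1$ on $B_{1/2}$. The competitor $u+\eta(\hat u-u)$ has gradient $(1-\eta)\nabla u+O(h)$, and (4.1) follows.

By (2.1) and Theorem 3.3(ii), $K$ has locally finite length. Hence $\rho_j\to\rho$ almost everywhere and in $L^1_{loc}$. If $x\in K\setminus\mathcal S$, then (4.1) gives $E_j(x,r)\le\varepsilon_0r$ for some fixed $r$ and all large $j$. So Theorem 3.3 applies, and $\mathcal S$ is closed.

The set $\mathcal S$ is $\mathcal H^1$-null because $\rho^p\in L^1_{loc}$. Both convergences hold away from $\mathcal S$ and the triple points. They extend across this closed null set by (2.1). ∎

Consequently, limit pairs satisfy (2.1), (2.2), (3.3) and Theorem 3.3(i)–(ii), after a slight decrease of $\varepsilon_0$. In particular $E(x,r)\ge\varepsilon_0r$ at singular points. By diagonal arguments, limits of (tame) limit pairs are (tame) limit pairs, with the same modes of convergence. Limits of singular points are singular. We record two facts about a global pair.

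- If $\rho\equiv0$, then $K$ is stationary and its blow-downs are lines or propellers. By monotonicity of the density, $K$ is a line or a propeller.
- If $\rho\not\equiv0$, Theorem 3.3(i) forces $E(0,R)\ge\varepsilon_0R$ for all large $R$. So $0$ is singular for every blow-down.

### 4.2. Inactive components

A component $G$ of $\Omega\setminus K$ is *inactive* if $\rho=0$ on $G$.

**Lemma 4.2.** *An inactive component $G$ of a limit pair is convex and is not compactly contained in $\Omega$.*

*Proof.* There are constants $c_j$ with $u_j-c_j\to0$ in $C^1_{loc}(G)$. Let $\Delta$ be an open triangle with two closed sides in $G$. Assume that its third side $S$ has $\mathcal H^1(K\cap S)=0$.

Let $\pi$ be the nearest point projection onto $S$. Let $I\subset S$ be a neighbourhood of $\pi(K\cap\overline\Delta)$ made of finitely many closed intervals, each meeting that set. Every fibre of $\pi$ in $\overline\Delta$ is connected and meets one of the two other sides. Hence $\overline{\partial\Delta\setminus I}\subset G$. Choose $\zeta\in C_c^\infty(G)$ equal to $1$ near this set.

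In $\Delta$, replace $u_j$ by $c_j+\zeta(u_j-c_j)$, and replace $K_j\cap\Delta$ by $I$. If an interval misses $\pi(K_j\cap\overline\Delta)$, attach it to the rest by a segment of length $o(1)$. The new crack is a continuous image of the old one with connected sets attached, so it is admissible. Letting $j\to\infty$ and shrinking $I$ gives
$$\int_\Delta\rho^p+\mathcal H^1(K\cap\Delta)\le\mathcal H^1(\pi(K\cap\Delta)).$$
So $K\cap\Delta$ is regular and parallel to $S$. It is empty, since otherwise it would reach the other sides.

Applying this to slightly larger triangles, we see that $[y,a]\cup[y,b]\subset G$ implies $[a,b]\subset G$. Polygonal paths in $G$ can thus be shortened to segments, and $G$ is convex.

Suppose that $G\Subset\Omega$. Fix a flat point $x\in\partial G$ and a small $r$. Cover the singular and triple points of $\partial G$ by finitely many disjoint discs of total perimeter less than $r^2$, whose boundaries cross $K$ transversally at flat points.

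Add these circles to $K_j$. With the arcs of $K_j$ that approximate $\partial G$, they enclose a region close to $G$. In this region, replace $u_j$ by a function that is constant outside $B_{2r}(x)$ and, in $B_r(x)$, is a Lipschitz extension of $u_j$ from the other side. Then remove the arc $K_j\cap B_r(x)$, which lies on a loop. We save at least $r$ and spend $Cr^2$, a contradiction. ∎

**Proposition 4.3.** *A global pair with an inactive component has $\rho\equiv0$. In any limit pair, each singular point has a neighbourhood that meets no inactive component.*

*Proof.* By Lemma 4.2 and (2.1), a global pair has finitely many inactive components, all unbounded. The recession cone of each has nonempty interior. Otherwise the blow-downs of its boundary would cover a ray twice, contrary to the convergence of length in Proposition 4.1.

Suppose that the first claim fails. Blowing down, we find a global pair with $0\in\mathcal S$, with $\rho=0$ on a sector $\{0<\arg z<\omega\}$, and with the ray $L=\{\arg z=\omega\}$ contained in $K$. By compactness, choose such a pair with $\omega$ maximal. Then $\omega<2\pi$.

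Almost every point of $L$ is flat, and there (3.3) shows that the other side is inactive too. One inactive component therefore has unbounded contact with $L$ from that side. Its recession cone is a sector with edge $L$. A further blow-down has either a larger $\omega$ or $\rho\equiv0$. Both are impossible.

For the second claim, Lemma 4.2 and (2.1) show that the inactive components form a locally finite family. If a singular point lay on the boundary of one of them, a blow-up there would contradict the first claim. ∎

Call a circle *good* if it meets $K$ only at flat points and transversally, and if $\rho>0$ on it, including both one-sided limits. In a region that meets no inactive component, almost every circle with a given centre is good.

## 5. Classification when the conjugate vanishes on the crack

### 5.1. A length–area inequality

In this section put $c=\cos\psi$, $s=\sin\psi$, and
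$$H=Pc^2+s^2,\quad M=c^2+Ps^2,\quad N=P^2c^2+s^2,\quad k(\psi)=\frac{P-1}2s^2-\frac1{2q}\log\frac N{P^2}.$$
Given $z=re^{i\theta}\ne0$, $u\in\mathbb R$ and $v>0$, define $R>0$, $m\in\mathbb R$, $\psi\in(0,\pi)$ and an angle $\vartheta$ by
$$z=Re^{i(\vartheta+\psi)}(Pc+is),\quad u=p\rho_0Rc,\quad v=p\rho_0^PRs,\quad\text{where }\rho_0^p=\frac{\kappa e^m}R.\tag{5.1}$$
These are smooth coordinates. Indeed, $u\,v^{-1/P}r^{(1-P)/P}$ is a constant multiple of $c\,s^{-1/P}N^{(1-P)/(2P)}$. This function maps $(0,\pi)$ onto $\mathbb R$ and has negative derivative $-s^{-1-1/P}N^{(1-3P)/(2P)}H$. The coordinates extend smoothly to $v=0$, $u\neq0$.

The quantities $m,\psi,\vartheta$ are invariant under rescaling, and the cracktip is $m=\vartheta=0$. Also $\theta=\vartheta+\Theta(\psi)$, where $\Theta$ increases from $0$ to $2\pi$.

Now let $u,v$ be conjugate functions with $v>0$. Write $\nabla u=t\rho_0e^{i(\vartheta+\psi+\alpha)}$ with $t\geq0$.

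**Lemma 5.1.** *On the graph of $(u,v)$, the form*
$$\omega:=M\,dm\wedge d\psi+d\Big(\frac1q\log r+k(\psi)\Big)\wedge d\vartheta$$
*is a nonnegative multiple of area. Its density vanishes only where $dm=d\vartheta=0$. It is at least $|te^{i\alpha}-1|^2/(Cr^2)$ when $te^{i\alpha}$ is near $1$.*

*Proof.* Define real $1$-forms by
$$\xi_1+i\xi_2=\frac{e^{-i(\vartheta+\psi)}dz}R,\qquad\eta_1=\frac{du}{\rho_0R},\qquad\eta_2=\frac{dv}{\rho_0^PR}.$$
Put $\mathsf a=Pc\,d\log R-ps\,d\psi$ and $\mathsf b=s\,d\log R+pc\,d\psi$. Differentiating (5.1) gives
$$\xi_1=\mathsf a-s\,d\vartheta,\quad\xi_2=\mathsf b+Pc\,d\vartheta,\quad\eta_1=\mathsf a+c\,dm,\quad\eta_2=\mathsf b+Ps\,dm.\tag{5.2}$$
With $\mathsf w=(s\mathsf a+c\mathsf b)\wedge dm+(s\mathsf b-c\mathsf a)\wedge d\vartheta$, we obtain
$$\begin{aligned}
\omega_1&:=\tfrac1p\eta_1\wedge\eta_2+\tfrac1q\xi_1\wedge\xi_2-\eta_1\wedge\xi_2=\tfrac1q\mathsf w-Pc^2\,dm\wedge d\vartheta,\\
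\omega_2&:=\tfrac1q\eta_1\wedge\eta_2+\tfrac1p\xi_1\wedge\xi_2-\xi_1\wedge\eta_2=-\tfrac1q\mathsf w-Ps^2\,dm\wedge d\vartheta,\\
\omega_3&:=\xi_2\wedge\eta_2+\eta_1\wedge\xi_1\\
&\phantom{:}=(Ps\mathsf b-c\mathsf a)\wedge dm-(Pc\mathsf b+s\mathsf a)\wedge d\vartheta-(P^2+1)cs\,dm\wedge d\vartheta.
\end{aligned}$$
Let $y=(P-1)^2c^2s^2/P$. In $(s^2+y)\omega_1+(c^2+y)\omega_2-cs\,\omega_3$, the terms in $dm\wedge d\vartheta$ and $dm\wedge d\log R$ cancel. What remains is
$$HM\,dm\wedge d\psi+\tfrac1qH\,d\log R\wedge d\vartheta+(P-1)csH\,d\psi\wedge d\vartheta .$$
This equals $H\omega$, because $r=R\sqrt N$.

On the graph, $\xi_1\wedge\xi_2$ is $R^{-2}$ times area, and
$$\eta_1=t(\cos\alpha\,\xi_1+\sin\alpha\,\xi_2),\qquad\eta_2=t^P(\cos\alpha\,\xi_2-\sin\alpha\,\xi_1).\tag{5.3}$$
Hence $H\omega=F\,\xi_1\wedge\xi_2$, with $F$ as in Lemma A.1. That lemma gives the inequalities. If $F=0$, then $\eta_i=\xi_i$, and (5.2) gives $dm=d\vartheta=0$. ∎

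We shall also use the force across a positively oriented circle:
$$T_0\nu\,d\mathcal H^1=-\tau(i\rho^Pdu+P\rho\,dv)=-\kappa e^{m+i(\vartheta+\psi+\alpha)}(it^P\eta_1+Pt\eta_2).\tag{5.4}$$
On circles centred at $0$ we have
$$e^{i\psi}(i\mathsf a+P\mathsf b)=pH\,d\psi+ip\,dk,\qquad p\int_0^\pi H\,d\psi=p\int_0^\pi M\,d\psi=\frac1\kappa.\tag{5.5}$$
So if $m$ and $\vartheta$ are constant in a slit plane, the total force has modulus $e^m$. In that case (2.2) forces $m=0$.

### 5.2. The classification

**Theorem 5.2.** *A global pair with $\rho\not\equiv0$ and $v=0$ on $K$ is a cracktip.*

*Proof.* In Steps 1–3 we assume that $0\in\mathcal S$.

*Step 1: a nodal domain.* There are no inactive components. Hence almost every circle with a given centre is good and meets $\{v=0\}$ transversally in finitely many points. We use only such circles.

By the maximum principle, the components of $\{v\ne0\}$ are unbounded and simply connected. Only finitely many meet a given disc, so one of them, $D$, has $0\in\partial D$. We may assume that $v>0$ in $D$. The function $u$ is single valued there.

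Every point of the continuum $\partial D\cup\{\infty\}$ has arbitrarily small neighbourhoods with finite boundary. So this continuum is locally connected, and a Riemann map $\Phi:\mathbb D\to D$ extends continuously to $\overline{\mathbb D}$ [Po, Theorem 2.1].

We claim that $u\circ\Phi$ extends continuously to $\partial\mathbb D\setminus\Phi^{-1}(\infty)$. A point $\zeta$ of this set is cut off by a crosscut lying on a circle $\partial B_\epsilon(\Phi(\zeta))$. By (2.1), we can choose the circle so that $u$ oscillates by at most $C\epsilon^{1/q}$ on the crosscut. For small $\epsilon$ the part of $D$ cut off is bounded. Its regular level curves of $v$ begin and end on the crosscut, and $u$ is monotone along them. This proves the claim.

The map $(u,v)$ takes $D$ into the upper half-plane with Jacobian $\rho^p\geq0$. Its degree on Jordan subdomains is nonnegative, so $u\circ\Phi$ is nondecreasing on each arc of $\partial\mathbb D\setminus\Phi^{-1}(\infty)$. It is strictly increasing, because smooth boundary points with $\rho>0$ are dense.

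Call its zeros *sources*; each arc has at most one. Normalize $u$ so that some source lies over $0$.

*Step 2: monotonicity.* Put
$$W(r):=\int_{D\cap\partial B_r}mM\,d\psi+k\,d\vartheta.$$
Suppose that no source lies over $\overline B_{r_2}\setminus B_{r_1}$, and that $n\geq1$ sources lie over $B_{r_1}$. In the annulus, $\psi$ tends to $0$ or $\pi$ at $\partial D$. By Step 1, its net increment along $D\cap\partial B_r$ is $n\pi$.

Apply Stokes' formula on $\{\epsilon<\psi<\pi-\epsilon\}$, with $k-k(\epsilon)$ in place of $k$, and let $\epsilon\to0$. The sides $\psi=\epsilon$ and $\psi=\pi-\epsilon$ contribute nothing. On each circle, $\int d\theta\le2\pi$ and $\int d\Theta(\psi)=2\pi n$. We obtain
$$0\le\int_{D\cap B_{r_2}\setminus B_{r_1}}\omega\le W(r_2)-W(r_1)-\frac{2\pi}q(n-1)\log\frac{r_2}{r_1}.\tag{5.6}$$

*Step 3: the two ends.* Let $r_j\to\infty$ or $r_j\to0$, with the rescalings converging to $(v_\infty,K_\infty)$. This pair satisfies the same hypotheses. After multiplying $r_j$ by a constant, $\partial B_1$ is one of its circles from Step 1. The rescaled arcs of $D\cap\partial B_{r_j}$ then converge and are bounded in number. In particular, there are finitely many sources.

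Consider one of these arcs. If the rescaled $|u|$ tends to infinity on it, then $m=O(\log|u|)$ and $d\psi=O(|u|^{-P})$, so its contribution to $W(r_j)$ is bounded. Otherwise $u$ converges in $C^1$. Its limit is nonzero at the ends of the arc, since a zero would produce a nearby source for all large $j$. Thus $W(r_j)$ is bounded.

Now (5.6) with $r_2\to\infty$ shows that there is exactly one source. It follows that $\int_D\omega<\infty$.

One of the arcs contains a zero of $u$. It converges to an arc in a component $D_\infty$ of $\{v_\infty>0\}$, on which $u$ converges and $\omega=0$. So $m$ and $\vartheta$ are constant in $D_\infty$. Since $v_\infty=0$ on $\partial D_\infty$, this domain is a slit plane, and then $m=0$.

Both limits are therefore cracktips, and $W(r_j)\to0$ at both ends. By (5.6), $\omega=0$ in $D$. The same reasoning shows that $(v,K)$ is a cracktip.

*Step 4: existence of a singular point.* Suppose that $\mathcal S=\emptyset$. The blow-downs are cracktips by the previous steps. So for large $r$, $K\cap\overline B_r$ is a finite graph with one vertex of degree one and all others of degree three. Such a graph contains a cycle. The cycle encloses an inactive component, contrary to Lemma 4.2. ∎

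### 5.3. Regularity up to the tip

**Proposition 5.3.** *Suppose that every blow-up of a limit pair at $0\in\mathcal S$ is a cracktip. Then near $0$, $K$ is a $C^{1,\alpha}$ arc ending at $0$, and $|z|\rho^p$ is bounded above and below by positive constants.*

*Proof.* By Proposition 4.1, $K$ is near $0$ an arc crossing each small circle once, and the bounds on $\rho$ hold. Normalize $u,v$ to vanish at $0$, with $v>0$ off $K$. Then $m\to0$, $te^{i\alpha}\to1$ and $W\to0$ as $r\to0$.

Let $\sigma(r)^2$ be the mean of $|te^{i\alpha}-1|^2$ on $\partial B_r$. By (5.2) and (5.3),
$$r(|\nabla m|+|\nabla\vartheta|)\le C|te^{i\alpha}-1|.$$
So on $\partial B_r$ we can write $m=\bar m+m'$ and $\vartheta=\bar\vartheta+\vartheta'$, with $\bar m,\bar\vartheta$ constant and $m',\vartheta'=O(\sigma)$. By (5.3), up to quadratic errors,
$$e^{i\alpha}(it^P\eta_1+Pt\eta_2)=i\eta_1+P\eta_2+iP(\eta_1-\xi_1)+(\eta_2-\xi_2).$$
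Divide the integral of (5.4) by $-\kappa e^{\bar m+i\bar\vartheta}$. Its imaginary part is $O(\sigma)$. By (5.2) and (5.5), its real part is, up to $O(\sigma^2)$,
$$\int p(1+m')H\,d\psi-p\vartheta'dk+p(P-1)cs\,dm-P\,d\vartheta=\frac1\kappa+p\int m'M\,d\psi+k\,d\vartheta .$$
Here we integrated by parts, using $\int d\vartheta=0$ and $H-(P-1)(c^2-s^2)=M$.

The force has modulus $1$ by (2.2). Hence
$$1=e^{\bar m}\big(1-\bar m+\kappa pW+O(\sigma^2)\big),\qquad\text{where }\kappa pW-\bar m=O(\sigma).$$
Taking logarithms gives $W(r)=O(\sigma(r)^2)$. By Lemma 5.1 and (5.6), the function $I(r)=\int_0^r\sigma(r')^2\,dr'/r'$ satisfies $I\le CW\le CrI'$. So $I$ decays like a power of $r$.

The annular means of $\vartheta$ therefore converge at a power rate. The rescaled $u,v$ are uniformly $C^2$ on slit annuli, so interpolation gives pointwise power rates for $\alpha$ and for $\vartheta$. The tangent to $K$ is $\pm e^{i(\vartheta+\alpha)}$, and its curvature is $O(1/r)$. Thus the tangent is Hölder continuous up to $0$. ∎

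**Corollary 5.4.** *The singular set of a constrained minimizer is discrete, and Proposition 5.3 applies at each of its points.*

*Proof.* A continuum of finite length is locally connected, so $v$ is locally constant on $K$. Theorem 5.2 thus applies to every blow-up along a convergent sequence of singular points. If singular points accumulated, blowing up at the scale of their mutual distance would give a cracktip with two singular points. ∎

## 6. Second variation and the number of components

In this section $(u,K)$ is a constrained minimizer in $B_2$ for which $\partial B_1$ is good. By Lemma 4.2, no inactive component meets $B_1$.

### 6.1. The basic identity

Put $O:=\{y\in B_1\setminus K:\rho(y)>0\}$, $\mathbf n:=J\tau$, and
$$A:=\rho^{p-2}(P\,\tau\otimes\tau+\mathbf n\otimes\mathbf n),\qquad\|S\|^2:=\int_OA^{-1}S\cdot S.$$
Let $\mathcal T$ consist of the functions $w\in H^1_{loc}(O)$ that vanish near $\partial B_1$ and have $\|A\nabla w\|<\infty$. Let $\Pi$ be the orthogonal projection onto the closure of $\{A\nabla w:w\in\mathcal T\}$.

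Differentiating the conjugacy relation gives $A\nabla\partial_eu+J\nabla\partial_ev=0$. For a vector field $X$ we may thus define
$$S_X:=-A\,DX^T\nabla u-J\,DX^T\nabla v=-A\nabla(X\cdot\nabla u)-J\nabla(X\cdot\nabla v).\tag{6.1}$$

**Lemma 6.1.** *Let $X\in C_c^\infty(B_1;\mathbb R^2)$ be locally constant near $K$. Let $w\in\mathcal T$ and $\phi\in C_c^\infty(O)$. Then*
$$\big\|\Pi\big(S_{JX}+A\nabla(\rho^{2-p}\phi)\big)\big\|\le\sqrt P\,\big\|S_X+A\nabla w-J\nabla\phi\big\|.\tag{6.2}$$

*Proof.* Transport $(u+tw,K)$ by $\mathrm{Id}+tX$. This preserves the length and the number of components. In the frame $(\tau,\mathbf n)$, write
$$DX=\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad\nabla w=\rho\,(\alpha,\beta).$$
After a change of variables, the bulk energy density is
$$\rho^p\,\frac{\Big[\big((1+td)(1+t\alpha)-t^2c\beta\big)^2+t^2\big((1+ta)\beta-b(1+t\alpha)\big)^2\Big]^{p/2}}{\big[(1+ta)(1+td)-t^2bc\big]^{P}}.$$
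The coefficient of $t^2$ integrates to
$$Q(X,w)=\int\rho^p\Big\{\frac{pP}2(\alpha-a)^2+\frac p2(\beta-b)^2+p(d\alpha-c\beta)-P(ad-bc)\Big\}.$$
If $w$ is bounded and $\nabla w\in L^p$, minimality and dominated convergence give $Q(X,w)\ge0$. By Lemma A.3 this holds for all $w\in\mathcal T$.

Replacing $X$ by $JX$ changes $(a,b,c,d)$ into $(-c,-d,a,b)$. Hence
$$\begin{aligned}Q(X,w)+\frac1PQ(JX,0)&=\frac p2\int\rho^p\Big\{\frac{(P(\alpha-a)+d)^2}P+(\beta-b-c)^2\Big\}\\&=\frac p2\|S_X+A\nabla w\|^2.\end{aligned}\tag{6.3}$$
Applied to $JX$, the same identity gives, for all $w'\in\mathcal T$,
$$0\le Q(JX,w')=Q(JX,0)+\frac p2\big(\|S_{JX}+A\nabla w'\|^2-\|S_{JX}\|^2\big).$$
Minimizing over $w'$ yields $\frac p2\|\Pi S_{JX}\|^2\le Q(JX,0)$. Together with (6.3), this is (6.2) for $\phi=0$.

In general, replace $X$ by $X+Y$ with $Y=\phi\rho^{-P}\mathbf n$. By (6.1), $S_Y=-J\nabla\phi$ and $S_{JY}=A\nabla(\rho^{2-p}\phi)$. ∎

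### 6.2. Translations of the components

Let $\Gamma_1,\dots,\Gamma_n$ be the components of $K$ contained in $B_1$, and assume $n\ge1$. Let $\Gamma_0$ be the union of the rest of $K$ with $\mathbb R^2\setminus B_1$. It is connected. Let $\delta(y)$ be the second smallest of the distances from $y$ to $\Gamma_0,\dots,\Gamma_n$. This function is positive and $1$-Lipschitz, and $\delta\ge\operatorname{dist}(\cdot,K)$.

Choose a maximal disjoint family of discs $B_{\delta_k/100}(y_k)$, where $y_k\in\overline B_1$ and $\delta_k=\delta(y_k)$. Let $\{\varphi_k\}$ be a partition of unity on $\overline B_1$ subordinate to the discs $B_{\delta_k/10}(y_k)$, with $|\nabla\varphi_k|\le C/\delta_k$. Choose an index $i(k)$ such that
$$\operatorname{dist}(y_k,\Gamma_{i(k)})\le\tfrac54\min_i\operatorname{dist}(y_k,\Gamma_i),$$
taking $i(k)=0$ whenever this is allowed.

Given $e_1,\dots,e_n\in\mathbb R^2$, put $e_0=0$ and $X=\sum_k\varphi_ke_{i(k)}$. Then $X=e_i$ wherever $\operatorname{dist}(\cdot,\Gamma_i)<\delta/2$. These fields form a space $\mathcal X$ of dimension $2n$.

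Let $o_k$ be the oscillation of $X$ on $B_{3\delta_k}(y_k)\cap\bigcup_i\Gamma_i$. We have $|DX|\le Co_k/\delta_k$ on $B_{\delta_k/10}(y_k)$. Therefore
$$[X]^2:=\sum_k\frac{o_k^2}{\delta_k}$$
defines a norm on $\mathcal X$. By (2.1) and Theorem 3.3(ii),
$$\int_{B_r(y)}\operatorname{dist}(\cdot,K)^{-\beta}\le C_\beta r^{2-\beta}\qquad(0<\beta<1).\tag{6.4}$$
From (2.1), the bound $|DX|\le C[X]\delta^{-1/2}$, and Morrey's lemma, we get
$$\|S_X\|+\|X\|_{C^{0,1/2}}\le C[X].\tag{6.5}$$

**Lemma 6.2.** *Let constrained minimizers $(u_j,K_j)$ in $B_2$ converge to a limit pair for which $\partial B_1$ is good. There are no $X_j\in\mathcal X_j$, $w_j\in\mathcal T_j$ and $\phi_j\in C_c^\infty(O_j)$ with*
$$[X_j]=1,\quad\sup|X_j|\to0,\quad\|J\nabla\phi_j\|\le C,\quad\|S_{X_j}+A_j\nabla w_j-J\nabla\phi_j\|\to0.$$

*Proof.* Suppose that they exist. Put $S_j'=S_{JX_j}+A_j\nabla(\rho_j^{2-p}\phi_j)$. By (6.2), $\|\Pi S_j'\|\le\epsilon_j$ for some positive $\epsilon_j\to0$.

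*Step 1: choice of a scale.* Let $\mathfrak m_j$ be the sum of the masses $o_k^2/\delta_k$ placed at the points $y_k$ and of the densities of $\|J\nabla\phi_j\|^2$ and $\epsilon_j^{-2}\|\Pi S'_j\|^2$. Its total mass is bounded. Set
$$g_k(y):=\Big(\frac{\delta(y)}{\delta_k}\Big)^{1/2}\Big(1+\frac{|y-y_k|}{\delta_k}\Big)^{-4}.$$
Since $\delta$ is Lipschitz, the terms with $\delta_k\in[r,2r]$ add up to at most $C(\delta(y)/r)^{1/2}\min\{1,(r/\delta(y))^2\}$. Summing over dyadic $r$ gives $\sum_kg_k\le C$.

Because $\sup|X_j|\to0$, there are $\eta_j\to0$ such that the indices with $\delta_k\le\eta_j$ carry at least half of $[X_j]^2$. One of these indices therefore satisfies
$$o_k>0,\qquad\int g_k\,d\mathfrak m_j\le C\,\frac{o_k^2}{\delta_k}.\tag{6.6}$$
The sets $\Gamma_1,\dots,\Gamma_n$ stay away from the good circle $\partial B_1$, so $y_k$ does too.

Rescale the pair at $(y_k,\delta_k)$, and replace $X_j$ by $(X_j-X_j(y_k))/o_k$. Scale $\phi_j$, $S_j'$ and $\Pi S'_j$ accordingly; all quadratic quantities are multiplied by $\delta_k/o_k^2$. The pairs converge to a global pair $(v,K)$.

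*Step 2: the limit.* By (6.6), $|DX_j|\le C\delta^{-3/4}$ on bounded sets. By (6.4), $X_j$ converges locally uniformly to a continuous $X$. Its oscillation on $K\cap\overline B_3$ is at least $1$.

The functions $\delta$ are bounded below on compact sets disjoint from $\mathcal S$, because $K_j$ is connected near each regular point. Hence $X$ is constant near each flat point. So $K$ is neither a line nor a propeller, and there are no inactive components.

Let $G$ be a component of $\mathbb R^2\setminus K$ adjacent to a flat arc. Let $G'$ be $G$ without its critical points. We use (6.6) and the fact that $\phi_j$ vanishes on $K_j$. They show that $\phi_j$ converges weakly in $H^1$, locally in $G'$ and up to the flat boundary points with $\rho>0$. The limit $\phi$ has zero trace there. On the same sets, $\Pi S_j'\to0$ in $L^2$.

We have $\int(S_j'-\Pi S_j')\cdot\nabla w'=0$ for all $w'\in\mathcal T_j$, including functions supported on one side of a flat arc. So the limit $S'$ is divergence free in $G'$ and has zero normal component at those boundary points. By (6.1), the function
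$$\Psi:=\rho^{2-p}\phi-JX\cdot\nabla u$$
solves $\operatorname{div}(A\nabla\Psi)=0$ in $G'$.

*Step 3: unique continuation.* Consider a flat arc of $\partial G$ near which $X=e$ and $\rho>0$. The function $\Psi+Je\cdot\nabla u$ solves the same equation and equals $\rho^{2-p}\phi$ near the arc. It has zero Dirichlet and conormal data there. Extending it by zero and using (H3), we find
$$\Psi=-Je\cdot\nabla u\quad\text{throughout }G'.$$

Suppose that two flat arcs of $\partial G$ carry different values of $X$. Then a directional derivative of $u$ vanishes in $G$, so $\nabla u$ is a nonzero constant there. All flat arcs of $\partial G$ are parallel to it, and the rest of $\partial G$ is $\mathcal H^1$-null. Hence almost every line in that direction that meets $G$ lies in $G$.

Some strip of bounded width then has energy at least $cR$ in $B_R$, for all large $R$. This contradicts the strong convergence of the gradients along blow-downs.

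So $X$ has a single value on the flat part of each $\partial G$. Any two flat points can be joined by a path that meets $K$ finitely often and only at flat points. Flat points are dense in $K$. Thus $X$ is constant on $K$, a contradiction. ∎

### 6.3. The dimension count

We now make the right side of (6.2) small. Given $X\in\mathcal X$, project $S_X$ onto the closure of $\{J\nabla\phi:\phi\in C_c^\infty(O)\}$. This gives
$$S_X=J\nabla\phi-A\xi,\qquad\operatorname{curl}\xi=0\text{ in }O,\qquad\|J\nabla\phi\|+\|A\xi\|\le C[X].$$
Let $n'$ be the number of critical points in $B_1\setminus K$. The complement of $O$ has $n+n'$ bounded components. So $n+n'$ linear conditions on $X$ make all periods of $\xi$ vanish. Then $\xi=\nabla w$, and we may choose $w$ to depend linearly on $X$.

Let $\zeta\in C_c^\infty(B_1)$ equal $1$ on the support of $X$, with $\nabla\zeta$ supported in an annulus of good circles. Then $\zeta w\in\mathcal T$, and
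$$S_X+A\nabla(\zeta w)-J\nabla(\zeta\phi)=wA\nabla\zeta-\phi J\nabla\zeta.\tag{6.7}$$
The function $\zeta\phi$ is a limit in norm of functions in $C_c^\infty(O)$, so it may be used in Lemma 6.2.

**Proposition 6.3.** *There is $n_0=n_0(p)$ such that every constrained minimizer in $B_2$ has at most $n_0$ components contained in $B_1$.*

*Proof.* First consider a sequence as in Lemma 6.2, and suppose that its number $n$ of components in $B_1$ tends to infinity.

The limit $v$ has nonzero one-sided derivatives along $\partial B_1$ at the points of $K$. Between those points it is analytic and nonconstant. So the number of local maxima of $v_j|_{\partial B_1}$ is bounded. By Lemma A.2, $n'$ is bounded.

Fix a thin annulus along $\partial B_1$ on which all fields of $\mathcal X_j$ vanish and $\rho_j$ is bounded above and below. The set $K_j$ cuts it into a bounded number of uniformly Lipschitz pieces. Put $h=n^{-1/4}$, and divide these pieces into $O(h^{-2})$ cells, uniformly bi-Lipschitz to squares of side $h$. Impose on $X$ the following conditions:

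- the periods of $\xi$ vanish;
- $w$ and $\phi$ have mean zero on each cell;
- $X$ vanishes on an $h$-net of $B_1$.

These are $n+O(\sqrt n)$ conditions in a space of dimension $2n$. So for large $n$ they have a solution with $[X]=1$.

By (6.5), $\sup|X|\le Ch^{1/2}$. Take a fixed $\zeta$ with gradient supported in the annulus. By Poincaré's inequality on the cells, the right side of (6.7) has norm $O(h)$. This contradicts Lemma 6.2.

Now take any sequence violating the proposition, and pass to a limit. Each point of $\overline B_1$ has a neighbourhood that meets a bounded number of components. At a regular point this follows from Proposition 4.1. At a singular point, take a small good circle, using Proposition 4.3, and apply the first part after rescaling. Compactness of $\overline B_1$ gives a contradiction. ∎

**Theorem 6.4.** *A tame global pair with $\rho\not\equiv0$ is a cracktip.*

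*Proof.* Let $(u_j,K_j)$ be the approximants. By Proposition 6.3, (2.1) and Lemma 2.2, for each $R$ and large $j$, the number of values of $v_j$ on $K_j\cap B_R$ is bounded independently of $R$. So $v(K)$ is finite. Every blow-down therefore vanishes on its crack, and is a cracktip by Theorem 5.2.

We can thus choose $R_0$ and $R_j\to\infty$ with two properties. The rescalings of $(u_j,K_j)$ by $R_j$ converge to a cracktip. And for $R_0\le R\le R_j$, the rescaling by $R$ is close to a cracktip on $B_2\setminus B_1$, in $C^2$ up to each side of the crack.

Suppose that $K_j$ has $n\ge1$ components in $B_{R_0}$ for infinitely many $j$. Rescale by $R_j$, and put $\epsilon_j=R_0/R_j$.

On the unit circle, the conjugate of the cracktip is a multiple of $sN^{-1/(2p)}$. Its logarithmic derivative in $\psi$ is $PHc/(sN)$, which has a single zero, and this zero is simple. So, after a change of sign, $v_j|_{\partial B_1}$ has one local maximum. Lemma A.2 gives $n'=0$.

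The $n$ period conditions therefore have a solution $X\in\mathcal X_j$ with $[X]=1$. All the sets $\Gamma_i$ with $i\ge1$ lie in $B_{\epsilon_j}$, and $\Gamma_0$ meets $\overline B_{\epsilon_j}$. By our preference for $i(k)=0$, the field $X$ is supported in $\overline B_{10\epsilon_j}$. So $\sup|X|\to0$ by (6.5).

The number of dyadic annuli between $10\epsilon_j$ and $1$ tends to infinity. On one of them, the energies of $w$ and $\phi$ tend to zero. This slit annulus is connected, and $\phi$ vanishes on the slit. Subtract from $w$ its mean there, and let $\zeta$ vary only there. By Poincaré's inequality, the right side of (6.7) tends to zero. This contradicts Lemma 6.2.

So in the original scale, $K_j\cap\overline B_R$ is connected for each $R\ge R_0$ and large $j$. Hence $v$ is constant on $K$, and Theorem 5.2 applies. ∎

As in Corollary 5.4, it follows that every tame pair has a discrete singular set.

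## 7. Conclusion and full regularity

**Proposition 7.1.** *Let $u$ be a minimizer with conjugate $v$. Let $B\Subset\Omega$ be a disc whose boundary avoids $\mathcal S$ and meets $K$ in a finite set. Then $v|_B$ is the conjugate function of a tame pair.*

*Proof.* Fix a disc $B'$ with $B\Subset B'\Subset\Omega$. For an integer $N$, minimize $\int_{B'}|\nabla u'|^p+\mathcal H^1(L)$ under the following conditions:

- $L\subset\overline B$ is compact and has at most $N$ components;
- $u'\in W^{1,p}\big(B'\setminus(L\cup(K\setminus B))\big)$, and $u'=u$ outside $B$.

By truncation and the theorems of Blaschke and Gołąb, there are uniformly bounded minimizers $u_N$. After deleting isolated points, they are constrained minimizers in $B$.

Cover $\mathcal S\cap\overline B$ by finitely many discs in general position, of small total perimeter. Replace $K$ inside them by their boundaries, and set $u=0$ there. The resulting crack in $\overline B$ has finitely many components. So the limit of the minimal values is at most $\int_{B'}\rho^p+\mathcal H^1(K\cap\overline B)$.

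By Ambrosio's compactness theorem [AFP], $u_N\to u'$ with $\mathcal F(u';B')\le\mathcal F(u;B')$ and $u'=u$ outside $B$. Thus $u'$ is a minimizer in $B'$. Denote its crack, conjugate and singular set by $K'$, $v'$ and $\mathcal S'$, with $v'=v$ outside $B$. In $B$, the function $v'$ is the conjugate function of a tame pair. In particular $\mathcal S'\cap B$ is countable.

It remains to prove that $v'=v$. Let $Z$ be the closure of the union of those components of $B'\setminus(K\cup K')$ on which $v\equiv v'$. By (H1), $Z\supset B'\setminus B$. Suppose that $B'\setminus Z$ has a component $U$. Then $\partial U\subset(K\cup K')\cap\overline B$, and $v=v'$ on $\partial U$.

We claim that $v(\partial U)$ has measure zero. The regular points of $K$ and of $K'$ give countably many values. The set $\mathcal S\setminus K'$ is $\mathcal H^1$-null and $v'$ is locally Lipschitz near it, so it gives a null set of values. The same holds for $\mathcal S'\setminus K$. Finally, $\mathcal S\cap\mathcal S'\cap\overline B$ lies in $B$ and is countable. This proves the claim.

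The outer boundary of $U$ is connected, so $v=v'$ is constant on it. By the maximum principle, both functions equal this constant in $U$. This contradicts the definition of $Z$. ∎

**Theorem 7.2.** *A global pair that is a limit of minimizers is a line or a propeller with $\rho\equiv0$, or a cracktip.*

*Proof.* Assume that $\rho\not\equiv0$. By Proposition 7.1 and compactness, $v$ is also the conjugate function of a tame pair in the plane. The crack of that pair is nonempty, since an entire $q$-harmonic function with linear energy growth is constant. By Theorem 6.4, $v$ is the conjugate of a cracktip.

So $K$ contains the half-line. Any other part of $K$ would contain a flat arc across which $\rho$ is continuous. By (3.3), this arc would be a segment in a level curve of $v$. But off the half-line, the direction $e^{i\psi}$ of $\nabla u$ is nowhere locally constant along such a curve. Hence $K$ is the half-line. ∎

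*Proof of Theorem 1.2.* Assertion (i) is Theorem 7.2. By Proposition 5.3, it implies that each singular point is the end of a $C^{1,\alpha}$ arc, with the stated growth of $\nabla u$. All other points are regular by Proposition 4.1. The remarks after Theorem 3.3 complete (ii) and (iv).

If (iii) failed, rescaling by the distance between two endpoints would give a global limit of minimizers with two singular points. This contradicts (i). ∎

## Appendix A. Auxiliary results

**Lemma A.1.** *Let $c^2+s^2=1$, $y=(P-1)^2c^2s^2/P$, $a_1=s^2+y$ and $a_2=c^2+y$. For $t\ge0$, put*
$$d_1=\frac{t^p}p+\frac1q-t,\qquad d_2=\frac{t^p}q+\frac1p-t^P,$$
$$F_0=a_1d_1+a_2d_2+(a_1t+a_2t^P)(1-\cos\alpha),\qquad F=F_0-cs(t^P-t)\sin\alpha.$$
*Then $F\ge F_0/C(p)$. In particular $F$ is nonnegative, vanishes only at $te^{i\alpha}=1$, and grows at least quadratically near that point.*

*Proof.* The substitution $(P,t,c,s,\alpha)\mapsto(1/P,t^P,s,c,-\alpha)$ reduces us to $P\ge1$. We claim that
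$$(t^P-t)^2\le2(P-1)(t^Pd_1+td_2).$$
For $t\ge1$, Young's inequality gives $t^P-t\le\frac{P-1}Pt(t^P-1)$, and clearly $t^P-t\le t^P-1$. Also
$$d_1=\int_1^t(\sigma^P-1)\,d\sigma\ge\frac{(t^P-1)^2}{2Pt^{P-1}}.$$
For $t\le1$, we have $t-t^P\le\frac{P-1}P(1-t^P)$ and $t-t^P\le t(1-t^P)$. Also
$$d_2=\int_{t^P}^1(1-\sigma^{1/P})\,d\sigma\ge\frac{(1-t^P)^2}{2P}.$$
The claim follows in both cases.

Since $a_1a_2\ge(P-1+1/P)c^2s^2$, we obtain
$$c^2s^2(t^P-t)^2\le2\lambda\,(a_1d_1+a_2d_2)(a_1t+a_2t^P),\qquad\lambda:=\frac{P-1}{P-1+1/P}<1.$$
With $\sin^2\alpha\le2(1-\cos\alpha)$, this gives $|F-F_0|\le\sqrt\lambda\,F_0$. ∎

The next count is in the spirit of [Ale].

**Lemma A.2.** *In the setting of Section 6, suppose that $v|_{\partial B_1}$ has $m$ local maxima. Then $v$ has at most $m-1$ critical points in $B_1\setminus K$.*

*Proof.* By the maximum principle, each component of $\{v>a\}\cap\overline B_1$ contains one of these maxima. At each critical point of level $a$, use (H1) to join two sectors of $\{v>a\}$ by an edge through the point.

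The resulting graph on the components of $\{v>a\}\cap\overline B_1$ has no loop or cycle. Otherwise a Jordan curve in $\{v\ge a\}$ would enclose a sector of $\{v<a\}$, contrary to the minimum principle. So, as $a$ decreases, every critical point merges two components. At most $m-1$ mergers can occur. ∎

**Lemma A.3.** *In the setting of Section 6, bounded functions with gradient in $L^p$ are dense in $\mathcal T$. They belong to $W^{1,p}(B_1\setminus K)$.*

*Proof.* The last assertion holds because isolated points are removable. By truncation, we may assume that $w\in\mathcal T$ is bounded. If $p\le2$, Hölder's inequality gives $\nabla w\in L^p$.

Let $p>2$. By Corollary 5.4 there are finitely many singular points in $B_1$, all of them tips. On a slit annulus of radii $r$ and $2r$ about a tip, $\rho$ is comparable to a constant. Interpolate there between $w$ and its mean, and keep the mean inside. By Poincaré's inequality, the error tends to zero with $r$. So we may assume that $w$ is constant near each tip.

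Away from the tips, $\rho$ is bounded. The triple points and the zeros of $\rho$, including one-sided zeros on $K$, form a countable compact set. This set has zero $H^1$-capacity, so we can cut $w$ off near it with a small error.

On the remaining region, $\rho$ is bounded below and $K$ is smooth. Then $w$ is $H^1$ on each side of $K$, and can be approximated by functions that are smooth up to each side. ∎
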